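\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\qlp}{U_q(\mathcal L\fg)}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}

\title{A direct proof of the Hernandez conjecture on simple $(q,t)$-characters}
\author{Claude}
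\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a direct proof that the simple $(q,t)$-characters of an untwisted
quantum loop algebra specialize at $t=1$ to the $q$-characters of the simple
modules. In classical types this is a theorem of Fujita and Qin, which rests on
the theory of core subcategories. We do without that theory, and without
Nakajima quiver varieties, cluster algebras and Schur--Weyl duality. Both
characters are read off from one simple module over a symmetric quiver Hecke
algebra, the first with its grading and the second without. The argument is the
same in every Dynkin type, including $\mathrm F_4$ and $\mathrm G_2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\fg$ be a complex simple Lie algebra and $\qlp$ its quantum loop algebra,
where $q\in\C^\times$ is not a root of unity. The finite-dimensional simple
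modules $L(m)$ of type $\mathbf 1$ are labelled by dominant monomials $m$
\cite{CP}. Their basic invariant is the $q$-character $\chi_q(L(m))$ of Frenkel
and Reshetikhin \cite{FR}. In types $\mathrm{ADE}$, Nakajima \cite{Nak} defined
a $t$-analog $\chi_{q,t}(L(m))$ by a Kazhdan--Lusztig algorithm and used quiver
varieties to prove
\begin{equation}\label{eq:KL}
\ev_{t=1}\chi_{q,t}(L(m))=\chi_q(L(m)).
\end{equation}
Hernandez extended the definition to every $\fg$ and conjectured that
\eqref{eq:KL} still holds \cite[Conjecture 7.3]{Her}.

Fujita, Hernandez, Oh and Oya \cite{FHOO} proved the conjecture in type
$\mathrm B$, and in any type for the modules of a core subcategory. From the
latter result Fujita and Qin \cite{FQ} deduced it in all classical types. They
raise the rank until $m$ fits into a core subcategory, and come back by a
freezing operator. Negu\c t \cite{Neg} has since given a uniform approach by
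shuffle algebras, conditional on a purity conjecture.

\subsection{Main result}
We prove \eqref{eq:KL} for all $\fg$ and all $m$ (Theorem \ref{thm:main}). This
contains the first main theorem of \cite{FQ}. It also covers types
$\mathrm F_4$ and $\mathrm G_2$, which to our knowledge were open.

The simplification lies in what is no longer needed. The theorem on core
subcategories depends on Q-data, quantum $T$-systems, identities between quantum
unipotent minors, denominators of $R$-matrices, generalized Schur--Weyl duality,
and finally the theorem of Varagnolo--Vasserot and Rouquier on symmetric quiver
Hecke algebras. We keep only the last of these. Otherwise we quote only the
basic facts listed in \S\ref{sec:pre} and \S\ref{ssec:KLR}. Our proof is
longer than the freezing argument taken alone, but it replaces both that
argument and the theorem to which it reduces.

Here is the idea. We arrange finitely many of the variables $Y_{i,q^p}$ in a row,
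by decreasing $p$, and colour them by the vertices of a simply-laced graph. A
graded module over the quiver Hecke algebra of this graph then has a character
in the quantum torus, which records the words of the module that fit into the
row. We prove two things by elementary means.
\begin{enumerate}
\item At $t=1$, the character of a simple module with dominant leading monomial
$m$ is $\chi_q(L(m))$ (Proposition \ref{prop:simple}).
\item Each standard basis element $E_t(m)$ is the character of a module with
simple head (Proposition \ref{prop:standard}).
\end{enumerate}
By Varagnolo--Vasserot and Rouquier, the composition factors below a simple head
are shifted to positive degrees. So (2) shows that the characters of the simple
modules satisfy the conditions defining $\chi_{q,t}(L(m))$, and (1) gives
\eqref{eq:KL}.

\subsection{Related work}
Statement (1) is essentially known. A relation of this kind between shifted
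Yangians and quiver Hecke algebras was found by Kamnitzer, Tingley, Webster,
Weekes and Yacobi \cite{KTWWY}. The unfolding needed in non-simply-laced types
is due to Nakajima and Weekes \cite{NW}. Varagnolo and Vasserot \cite{VV2} proved
a corresponding equivalence of categories for shifted quantum loop algebras by
means of Coulomb branches. We prove the small part that we need by hand, with the
difference operators of \cite{GKLO,FT}; Lemma \ref{lem:gen} is a version of a
generation theorem of Weekes \cite{Wee}.

Our character is Feigin's homomorphism \cite{Ber} in other variables. The
auxiliary colours play the role of Webster's red strands, and the passage from
positive gradings to canonical bases follows \cite{Web}. The algebras $\cU_k$ of
\S\ref{ssec:level} come from the upper bounds of Berenstein and Zelevinsky
\cite{BZ}. The work closest in aim is \cite{Neg}, which constructs $t$-analogs of
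the simple $q$-characters with every defining property of $\chi_{q,t}$ except
triangularity. The new step here is (2), which yields triangularity.

We do not discuss the application to twisted algebras in \cite{FQ}. That is a
separate statement, now proved in general in \cite{NeW}.

\subsection{Organization}
Section \ref{sec:pre} recalls the definitions and states the theorem. Section
\ref{sec:main} proves it, except for Proposition \ref{prop:simple}, whose proof
occupies Section \ref{sec:simple}.

\section{$q$-characters and their $t$-analogs}\label{sec:pre}

This section collects known material. Our conventions are those of
\cite[\S2]{FQ}, except that we shift the index of the monomials $A$.

\subsection{Notation}
Put $\N=\Z_{\ge0}$. Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\fg$, and
let $d_i$ be the least positive integers for which $b_{ij}=d_ic_{ij}$ is
symmetric. Write $i\sim j$ if $c_{ij}<0$. In that case one of $d_i,d_j$ divides
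the other, and $b_{ij}=-\max(d_i,d_j)$.

The \emph{level} of $k=(i,p)\in I\times\Z$ is $p$. We put $k^\pm=(i,p\pm2d_i)$,
$Y_k=Y_{i,q^p}$ and
\[
A_k=A_{i,q^{p+d_i}}=Y_kY_{k^+}\prod_{j\sim i}\ \prod_{r=1}^{-c_{ji}}
Y_{(j,\,p+d_i+c_{ji}+2r-1)}^{-1}.
\]
A \emph{monomial} is a Laurent monomial $m=\prod_kY_k^{\deg_km}$. It is
\emph{dominant} if all $\deg_km\ge0$. We put
\[
n_k(m)=\deg_km-\deg_{k^+}m .
\]
The $A_k$ are algebraically independent. Write $A^v=\prod_kA_k^{v_k}$, and
$m'\le m$ if $m'=mA^{-v}$ with $v\ge0$.

The levels in the double product above lie strictly between those of $k$ and
$k^+$. So if $0\ne v\ge0$, the highest and lowest levels in $A^{-v}$ are
distinct and carry only negative exponents. This has two consequences for
dominant monomials $m'\le m$.
\begin{enumerate}
\item[(Q1)] The levels in $m'$ lie between the extreme levels in $m$. If $m$
involves only one level, then $m'=m$.
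\end{enumerate}

Fix a logarithm of $q$. For $k=(i,p)$ and $l=(j,s)$, put
\[
\br u=q^{u/2}-q^{-u/2},\qquad
\theta_{ij}(u)=\frac{\br{u-b_{ij}}}{\br{u+b_{ij}}},\qquad
\theta_{kl}(u)=\theta_{ij}(u+p+d_i-s-d_j).
\]
For $n\in\Z$, the series $\br{u+n}$ is a unit of $\C[[u]]$ unless $n=0$, when it
has a simple zero.

\subsection{The $q$-characters}
On a finite-dimensional module $V$, the two Drinfeld--Cartan series of the node
$i$ are the expansions of one rational function $\phi_i(z)$ \cite[\S3]{GTL}. For
$k=(i,p)$, let $\phi_k(u)$ be the Laurent expansion of $\phi_i(q^{p+d_i+u})$ at
$u=0$. The $\ell$-weight space $V_m$ is the joint generalized eigenspace of the
$\phi_k(u)$ with eigenvalues $\psi_k(m;u)$. These are multiplicative in $m$, and
for $l=(j,s)$ one has
\begin{equation}\label{eq:psi}
\psi_k(Y_l;u)=\Bigl(\frac{\br{u+p-s+2d_i}}{\br{u+p-s}}\Bigr)^{\delta_{ij}},
\qquad \psi_k(A_l^{-1};u)=\theta_{kl}(u).
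\end{equation}
Thus $n_k(m)$ is the order of the pole of $\psi_k(m;u)$ at $u=0$, a zero being
counted negatively. The $q$-character $\chi_q(V)=\sum_m(\dim V_m)\,m$ is
multiplicative \cite{FR}, and $L(m)$ is a subquotient of
$\bigotimes_kL(Y_k)^{\otimes\deg_km}$. We use the following facts from
\cite[Theorem 4.1 and \S6]{FM}.
\begin{enumerate}
\item[(Q2)] Every monomial of $\chi_q(L(m))$ is $\le m$, and $\dim L(m)_m=1$.
If $Y_kA^{-v}\ne Y_k$ occurs in $\chi_q(L(Y_k))$, then $v_k>0$, and $v_l=0$ for
all $l$ of lower level than $k$.
\end{enumerate}

\subsection{Local form of the Drinfeld relations}\label{ssec:local}
The following description is standard; compare \cite{You}. For a Laurent
polynomial $G=\sum G_nz^n$, let $x_i^\pm(G)$ be the operator
$\sum G_nx^\pm_{i,n}$ on $L(m)$. Bracketing with $h_{i,1}$ multiplies $G$ by a
nonzero multiple of $z$, so the kernel of $G\mapsto x_i^\pm(G)$ is a nonzero
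ideal. By the Chinese remainder theorem, $x_i^\pm(G)$ is a finite sum of terms,
each depending only on a finite jet of $G$ at one point of $\C^\times$. For
$k=(i,p)$, denote the terms of $x_i^+(G)$ and $x_i^-(G)$ at $q^{p+d_i}$ by
$e_k(g)$ and $f_k(g)$, where $g(x)=G(q^{p+d_i+x})$. These are then defined for
all $g\in\C[[x]]$, and vanish when $g$ has high order.

The Drinfeld relations say that $\br{2d_i}[x_i^+(G),x_j^-(G')]$ is $\delta_{ij}$
times the sum of the residues of $GG'\phi_i\,dz/z$ on $\C^\times$, and that
moving $\phi_i(q^u)$ to the right of $x_j^-(G)$ multiplies $G(q^w)$ by
$\theta_{ij}(u-w)$. After rescaling each $e_k$ by a constant, we get
\begin{equation}\label{eq:rel}
\begin{aligned}
{}[e_k(g),f_l(g')]&=\delta_{kl}\Res_{u=0}\,g(u)g'(u)\phi_k(u),\\
\phi_k(u)f_l(g)&=f_l\bigl(\theta_{kl}(u-x)g(x)\bigr)\phi_k(u),
\end{aligned}
\end{equation}
where $\theta_{kl}(u-x)$ is expanded in $\C((u))[[x]]$. The term of $x_i^\pm(G)$
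at a point $a$ multiplies $\ell$-weights by $A_{i,a}^{\pm1}$, so only points of
$q^\Z$ contribute. Hence $L(m)$ is spanned by products of $f$'s applied to
$L(m)_m$. Since $L(m)$ is simple, the joint kernel of the $e$'s is $L(m)_m$.

\subsection{The $(q,t)$-characters}
The quantum torus is the free $\Z[t^{\pm1/2}]$-module on the monomials, with the
product $m*m'=t^{\gamma(m,m')/2}mm'$. Here $\gamma$ is Hernandez's skew-symmetric
form, built from the inverse of the quantum Cartan matrix. All we need to know
about it is
\begin{equation}\label{eq:gamma}
\gamma(A_k,m)=2n_k(m);
\end{equation}
see \cite[Proposition 3.12]{Her}. Products written without $*$ are commutative
products. The bar involution inverts $t^{1/2}$ and fixes the monomials. We write
$\doteq$ for equality up to a power of $t^{1/2}$.

Let $K_{i,t}$ be the $*$-subalgebra generated by the $Y_k(1+A_k^{-1})$ with
$k\in\{i\}\times\Z$ and the $Y_l^{\pm1}$ with $l\notin\{i\}\times\Z$. Put
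$K_t=\bigcap_iK_{i,t}$. By \cite[Theorem 5.11]{Her} and \cite[Remark 7.2]{HO},
there is a unique $F_t(Y_k)\in K_t$ equal to $Y_k$ plus a combination of lower
monomials. For a dominant monomial $m=Y_{k_1}\cdots Y_{k_r}$, written with weakly
decreasing levels, put
\[
E_t(m)\doteq F_t(Y_{k_1})*\dots*F_t(Y_{k_r}),
\]
normalized so that $m$ has coefficient $1$. By definition, $\chi_{q,t}(L(m))$ is
the unique bar-invariant element of
\begin{equation}\label{eq:def}
E_t(m)+\sum_{m'<m,\ m'\text{ dominant}}t^{-1}\Z[t^{-1}]\,E_t(m').
\end{equation}

\begin{thm}\label{thm:main}
For every complex simple Lie algebra $\fg$ and every dominant monomial $m$, we
have $\ev_{t=1}\chi_{q,t}(L(m))=\chi_q(L(m))$.
\end{thm}

\section{Characters of quiver Hecke modules}\label{sec:main}

We define the character in \S\S\ref{ssec:KLR}--\ref{ssec:ch}, compare it with
$\chi_q(L(m))$ and $E_t(m)$ in \S\S\ref{ssec:simple}--\ref{ssec:standard}, and
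prove Theorem \ref{thm:main} in \S\ref{ssec:proof}.

\subsection{Quiver Hecke algebras}\label{ssec:KLR}
Let $\Gamma$ be a finite simple graph with an orientation. We call its vertices
\emph{colours}. Put $\iota\cdot\iota'=2,-1,0$ according as the colours
$\iota,\iota'$ are equal, adjacent or neither. The quiver Hecke algebra $R$ is
the algebra of operators on $\bigoplus_\nu\C[x_1,\dots,x_n]1_\nu$, where
$\nu=\nu_1\cdots\nu_n$ runs over the words in the colours, generated by the
projections $1_\nu$, the $x_r$, and
\[
\tau_r(F1_\nu)=
\begin{cases}
(x_r-x_{r+1})^{-1}(F-s_rF)\,1_\nu&\text{if }\nu_r=\nu_{r+1},\\
(x_r-x_{r+1})(s_rF)\,1_{s_r\nu}&\text{if }\nu_r\to\nu_{r+1},\\
(s_rF)\,1_{s_r\nu}&\text{otherwise.}
\end{cases}
\]
It is graded by $\deg x_r=2$ and $\deg\tau_r1_\nu=-\nu_r\cdot\nu_{r+1}$. A
\emph{module} will mean a finite-dimensional graded $R$-module $M$ whose words
(the $\nu$ with $1_\nu M\neq0$) are rearrangements of one another. In graded
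dimensions $\dim_t$ and in Grothendieck groups, degree $d$ is recorded by
$t^{-d}$. The first three facts below are from \cite[\S\S2--3]{KL}; see also
\cite{Rou}.
\begin{enumerate}
\item[(H1)] $R$ is spanned by the $\tau_wF1_\nu$, where $F$ is a polynomial and
$\tau_w$ is formed from a chosen reduced expression of the permutation $w$.
Another choice changes $\tau_w1_\nu$ by such terms with shorter $w$.
\item[(H2)] The induction product $M\circ M'$ is associative and exact, and
\[
\dim_t1_\nu(M\circ M')=\sum t^{\,\sum\nu_r\cdot\nu_s}\,
\dim_t1_{\nu'}M\ \dim_t1_{\nu''}M'.
\]
The outer sum runs over the splittings of $\nu$ into two subwords $\nu',\nu''$.
The inner sum runs over the positions $r<s$ with $r$ in $\nu''$ and $s$ in $\nu'$.
\item[(H3)] A simple module stays simple when its grading is forgotten. Exactly
one of its shifts $S$ is self-dual, and then all $\dim_t1_\nu S$ are
bar-invariant. Over $\Q(t)$, the Grothendieck ring is generated by the
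one-dimensional modules with one-letter words.
\item[(H4)] If $N$ has a simple self-dual head $S$, then
$[N]\in[S]+\sum_{S'}t^{-1}\N[t^{-1}]\,[S']$, where $S'$ runs over the self-dual
simple modules.
\end{enumerate}
Fact (H4) is our one deep input. The projective covers of the self-dual simple
modules give Lusztig's canonical basis \cite{VV1,Rou}, which is almost
orthonormal \cite[Theorem 14.2.3]{Lus}. This is (H4) for the projective cover of
$S$, of which $N$ is a quotient.

\subsection{A row of sites}\label{ssec:row}
Let $\Sigma$ be the set of all $k\in I\times\Z$ with level in a given finite
interval, and put $\Omega=\{k\in\Sigma\mid k^+\in\Sigma\}$. Arrange $\Sigma$ from
left to right by weakly decreasing level. Immediately to the left of each $k$,
insert an auxiliary element $k'$. Call the resulting row $W$, and its elements
\emph{sites}.

The site $(i,p)$ gets the colour $(i,\ p\bmod2d_i)$. Each $k'$ gets a colour of
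its own, with a single arrow, pointing to the colour of $k$. Fix a total order on
$I$, and draw an arrow from the colour of $(j,s)$ to that of $(i,p)$ when
\[
i\sim j,\qquad j>i,\qquad s-p\text{ is an odd multiple of }\min(d_i,d_j).
\]
This defines $\Gamma$. The pairs $(k^+,k)$ with $k\in\Omega$ are exactly the pairs
of consecutive sites of the same colour. Let $W_k$ be the set of sites between
$k^+$ and $k$ whose colour is adjacent to that of $k$. Let $(\epsilon_l)$ be the
standard basis of $\Z^W$. For $k\in\Omega$, $\ba\in\Z^W$ and $v\in\Z^\Omega$, put
\[
n_k(\ba)=a_k+a_{k^+}-\sum_{l\in W_k}a_l,\qquad
\partial_k=\epsilon_k-\epsilon_{k^+},\qquad
\partial v=\sum_{k\in\Omega}v_k\partial_k .
\]

To compare $n_k(\ba)$ with $n_k(m)$, put
\[
\lambda_{ii}(u)=\frac1{\br{u+d_i}\br{u-d_i}},\qquad
\lambda_{ij}(u)=\prod_{r=1}^{-c_{ji}}\br{u-b_{ij}-(2r-1)d_j}\quad(i\ne j).
\]
For $k=(i,p)\in\Omega$ and $l=(j,s)\in\Sigma$, put
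$\lambda_{kl}(u)=\lambda_{ij}(u+p+d_i-s)$. Put $\lambda_{kk'}(u)=u$, and
$\lambda_{kl}=1$ for the other auxiliary sites $l$. By telescoping,
\begin{equation}\label{eq:tel}
\lambda_{ij}(u+d_j)/\lambda_{ij}(u-d_j)=\theta_{ij}(u),\qquad\text{so}\qquad
\lambda_{kl}/\lambda_{kl^+}=\theta_{kl}\quad(k,l\in\Omega).
\end{equation}

\begin{lem}\label{lem:pole}
Let $k\in\Omega$. The order of the pole of $\lambda_{kl}$ at $0$ is
$n_k(\epsilon_l)$. Moreover, $n_k(\partial v)=n_k(A^{-v})$ for all
$v\in\Z^\Omega$.
\end{lem}
\begin{proof}
The first claim is immediate unless $k=(i,p)$ and $l=(j,s)$ with $i\sim j$. In
that case put $d=\min(d_i,d_j)$. Then $\lambda_{kl}$ has a simple zero if
$s\in\{p+d,p+3d,\dots,p+2d_i-d\}$, that is, if $l\in W_k$, and is a unit
otherwise. The second claim follows by taking orders of poles in \eqref{eq:tel}
and \eqref{eq:psi}.
\end{proof}

\subsection{The character}\label{ssec:ch}
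For $\ba\in\N^W$, let $\nu(\ba)$ be the word obtained by reading the row and
writing the colour of each site $l$ exactly $a_l$ times. These $a_l$ letters form
\emph{block} $l$. Let $P$ be the polynomial ring in the $x_r$, let $P_\ba$ be its
subring of polynomials symmetric in each block, and let $\Delta_\ba=\tau_w$ for
the longest permutation $w$ preserving the blocks. The $x_r$ and the $\tau_r$
inside the blocks generate the nil-Hecke algebra
$H_\ba=\operatorname{End}_{P_\ba}(P)=P\Delta_\ba P$ \cite[\S2.2]{KL}. For a module
$M$, put
\[
M[\ba]=1_{\nu(\ba)}M,\qquad M_\ba=\Delta_\ba M[\ba],\qquad
D_\ba(M)=\frac{\dim_tM[\ba]}{\prod_l[a_l]_t!},
\]
with bar-invariant $t$-factorials. Then $M[\ba]=P\otimes_{P_\ba}M_\ba$. So
$M\mapsto M_\ba$ is exact, and $D_\ba(M)\doteq\dim_tM_\ba$. All three are taken
to be zero if $\ba$ has a negative entry.

Call $\ba$ a \emph{weight} of $M$ if $M_\ba\ne0$. Any two weights differ by
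$\partial v$ for a unique $v\in\Z^\Omega$. If $M$ has weights, its \emph{top} is
the lexicographically largest one, reading from the left. We say that $M$ has
\emph{type} $m$ if its top $\ba$ satisfies $n_k(\ba)=n_k(m)$ for all
$k\in\Omega$. Such monomials $m$ exist, and for each of them we put
\[
\ch_m(M)=\sum_{v\in\Z^\Omega}D_{\ba+\partial v}(M)\;mA^{-v}.
\]
By Lemma \ref{lem:pole}, the weight $\ba+\partial v$ and its monomial $mA^{-v}$
have the same $n_k$ for all $k\in\Omega$.

\begin{eg}
Take type $\mathrm C_2$ with $(d_1,d_2)=(2,1)$, and levels $0,\dots,6$. The sites
$(2,6)$, $(1,5)$, $(2,4)$, $(1,3)$, $(2,2)$, $(1,1)$, $(2,0)$ have colours
$o,a,o,b,o,a,o$, where $o$ is adjacent to $a$ and $b$. The two-dimensional simple
module with words $oabo$ and $obao$ has four weights. Its character
$Y_{(2,0)}(1+A_{(2,0)}^{-1}(1+A_{(1,1)}^{-1}(1+A_{(2,4)}^{-1})))$ is the
$q$-character of the vector representation.
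\end{eg}

\begin{lem}\label{lem:mult}
Let $M,M'$ have types $m,m'$. The top of $M\circ M'$ is the sum of their tops, and
\[
\ch_{mm'}(M\circ M')\doteq\ch_{m'}(M')*\ch_m(M).
\]
\end{lem}
\begin{proof}
Sum the formula of (H2) over the splittings inside each block. This gives
\[
D_\bc(M\circ M')=\sum_{\ba+\bb=\bc}t^{\kappa(\ba,\bb)}D_\ba(M)D_\bb(M'),\qquad
\kappa(\ba,\bb)=\sum_la_lb_l+\sum_{l_1\text{ left of }l_2}(l_1\cdot l_2)\,
a_{l_2}b_{l_1},
\]
where $l_1\cdot l_2$ is the pairing of the colours. In particular the tops add.
One reads off $\kappa(\partial_k,\bb)=n_k(\bb)$ and
$\kappa(\ba,\partial_k)=-n_k(\ba)$. If $\ba,\bb$ are the tops, then by
\eqref{eq:gamma} and Lemma \ref{lem:pole} the number
$\kappa(\ba+\partial v,\bb+\partial v')-\frac12\gamma(m'A^{-v'},mA^{-v})$ does not
depend on $v$ and $v'$.
\end{proof}

\begin{lem}\label{lem:exist}
Every monomial $m$ is a type of some simple module.
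\end{lem}
\begin{proof}
For $k\in\Sigma$, there are one-dimensional modules with words
$\nu(\epsilon_{k'})$ and $\nu(\epsilon_{k'}+\epsilon_k)$. Their tops are
$\epsilon_{k'}$ and $\epsilon_{k'}+\epsilon_k$. Taking products and then a
composition factor, we see that every $\ba\in\N^W$ with all $a_{k'}\ge a_k$ is the
top of a simple module. Now
\[
n_k(\ba)=\Bigl(a_{k^+}-\sum_{l\in W_k\cap\Sigma}a_l\Bigr)-(a_{k'}-a_k).
\]
Choose the entries on $\Sigma$ from right to left, so large that the first bracket
is at least $n_k(m)$ for all $k\in\Omega$. Then choose the $a_{k'}\ge a_k$ so that
$n_k(\ba)=n_k(m)$.
\end{proof}

\subsection{Simple modules}\label{ssec:simple}
The next statement ignores the grading. We prove it in \S\ref{sec:simple}.

\begin{prop}\label{prop:simple}
Let $S$ be a simple module with top $\ba$.
\begin{enumerate}
\item We have $\dim S_\ba=1$, and every weight of $S$ is $\ba+\partial v$ with
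$v\ge0$.
\item Let $m$ be dominant, let $J\subset\Omega$, and suppose that
$n_k(\ba)=n_k(m)$ for all $k\in J$. Then
$\dim S_{\ba+\partial v}=\dim L(m)_{mA^{-v}}$ for all $v\in\N^J$.
\end{enumerate}
\end{prop}

From now on, let $\cD$ be the set of dominant monomials with levels in a fixed
finite interval. It suffices to prove Theorem \ref{thm:main} for $m\in\cD$. By
(Q1), a dominant monomial below an element of $\cD$ lies in $\cD$. We take
$\Sigma$ so large that the following holds for all $m\in\cD$.
\begin{enumerate}
\item[$(\ast)$] If $mA^{-v}$ occurs in $\prod_k\chi_q(L(Y_k))^{\deg_km}$, then
$v_l=0$ and $n_l(mA^{-v})=0$ for all $l\notin\Omega$.
\end{enumerate}
This is possible because it is enough to arrange it for the finitely many
$Y_k\in\cD$.

Let $S$ be a self-dual simple module of type $m\in\cD$. By (H3), $(\ast)$ and
Proposition \ref{prop:simple} with $J=\Omega$, the element $B_t(m)=\ch_m(S)$ is
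bar-invariant, has coefficients in $\N[t^{\pm1}]$, and satisfies
\begin{equation}\label{eq:spec}
\ev_{t=1}B_t(m)=\chi_q(L(m)).
\end{equation}
In particular, $m$ has coefficient $1$ in $B_t(m)$. Our task is to show that
$B_t(m)$ lies in the set \eqref{eq:def}.

If $M$ has top $\ba$ and $\dim M_\ba=1$, exactly one composition factor of $M$ has
top $\ba$. We denote it by $M^\sharp$.

\begin{lem}\label{lem:indep}
The element $B_t(m)$ does not depend on the choice of $S$.
\end{lem}
\begin{proof}
Let $S'$ be another choice, and let $T$ be simple of type $m^{-1}$. The simple
modules $Z=(S\circ T)^\sharp$ and $Z'=(T\circ S')^\sharp$ have type $1$, so their
characters are $\doteq1$ by \eqref{eq:spec}. Both $S\circ Z'$ and $Z\circ S'$ are
subquotients of $S\circ T\circ S'$ with the same top as it. So both have the
composition factor $S''=(S\circ T\circ S')^\sharp$. By \eqref{eq:spec},
$\ch_m(S'')$ and $\ch_m(S\circ Z')\doteq\ch_m(S)$ agree at $t=1$. Hence no other
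composition factor of $S\circ Z'$ has a weight, and $\ch_m(S)\doteq\ch_m(S'')$. In
the same way $\ch_m(S')\doteq\ch_m(S'')$. Now compare the coefficients of $m$.
\end{proof}

\subsection{Monomials with a single level}\label{ssec:level}
Put $\Pi_n(\xi)=\prod_{r=1}^n(1+t^{n+1-2r}\xi)$, which is $1$ for $n\le0$. For
$k\in I\times\Z$, let $\cU_k$ be the $\Q(t^{1/2})$-span of the elements
$m\,\Pi_{n_k(m)}(A_k^{-1})$, where $m$ runs over all monomials. Since
$n_k(A_k)=0$, an element lies in $\cU_k$ exactly when its part in each coset
$mA_k^\Z$ is divisible by $\Pi_{n_k(m)}(A_k^{-1})$. Put $\cU=\bigcap_k\cU_k$.

\begin{lem}\label{lem:U}
\begin{enumerate}
\item We have $K_t\subset\cU$.
\item If $M$ has type $m$, then $\ch_m(M)\in\cU_k$ for all $k\in\Omega$.
\item If $0\ne y\in\cU$, then some maximal monomial of $y$ is dominant.
\end{enumerate}
\end{lem}
\begin{proof}
We first check that $\cU_k$ is closed under $*$. Put $\xi=A_k^{-1}$, $n=n_k(m)$
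and $n'=n_k(m')$. By \eqref{eq:gamma},
\[
m\Pi_n(\xi)*m'\Pi_{n'}(\xi)\doteq mm'\,\Pi_n(t^{-n'}\xi)\,\Pi_{n'}(t^n\xi).
\]
Each factor $1+t^e\xi$ of $\Pi_{n+n'}(\xi)$ occurs on the right: in the first
product if $e<n-n'$, and in the second if $e>n-n'$.

(1) Let $k=(i,p)$. The generator $Y_k(1+A_k^{-1})$ of $K_{i,t}$ lies in $\cU_k$.
All monomials of the other generators have $n_k\le0$.

(2) Changing the type multiplies the character by a monomial with $n_k=0$, which
preserves $\cU_k$. So by (H3) and Lemma \ref{lem:mult} we may assume that $M$ is
one-dimensional with a one-letter word. Its weights are the $\epsilon_l$ with $l$
of that colour. They have $n_k\le0$, except for $\epsilon_{k^+}$ and $\epsilon_k$.
If these occur, they contribute a multiple of $m'(1+A_k^{-1})$ with $n_k(m')=1$.

(3) List $I\times\Z$ by weakly increasing level, and write $m\prec mA^v$ when the
first nonzero entry of $v$ is positive. Let $m$ be a $\prec$-maximal monomial of
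$y$. It is also maximal for $\le$. Suppose that it is not dominant, and choose
$k^+$ of lowest level with $\deg_{k^+}m<0$. Then $n_k(m)>\deg_km\ge0$. No $mA_k^r$
with $r>0$ occurs in $y$. By divisibility, some $m_1=mA_k^{-r}$ with $r\ge n_k(m)$
does occur. Now $\deg_km_1<0\le\deg_{k^-}m_1$. No $m_1A_{k^-}^r$ with $r>0$ occurs
in $y$, since such a monomial is $\succ m$. So the step can be repeated with
$k^-$, then with $k^{--}$, and so on. This gives infinitely many monomials of $y$,
which is absurd.
\end{proof}

\begin{cor}\label{cor:level}
If $m\in\cD$ involves only one level, then $B_t(m)=E_t(m)$.
\end{cor}
\begin{proof}
Both sides lie in $\cU$, by Lemma \ref{lem:U} (1), (2) and $(\ast)$. The monomials
of their difference are $<m$, so by (Q1) none is dominant. Apply Lemma
\ref{lem:U} (3).
\end{proof}

In particular $F_t(Y_k)=B_t(Y_k)$ for $Y_k\in\cD$. So for $m\in\cD$, the element
$E_t(m)$ has nonnegative coefficients and the same monomials as the product in
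$(\ast)$.

\subsection{The standard basis}\label{ssec:standard}
Picture a permutation $w$ carrying one word to another as a family of coloured
strands. If every pair of strands crossed by $w_1$ is also crossed by $w$, then
$w$ has a reduced expression in which $w_1$ is performed first. We then say that
$w$ \emph{begins with} $w_1$. For $k\in\Omega$, the \emph{left move} at $k$ carries
the first strand of block $k$ to the end of block $k^+$. It changes $\ba$ into
$\ba-\partial_k$ and crosses only strands of other colours. Its inverse is the
\emph{right move}.

\begin{lem}\label{lem:sort}
Let $w$ carry a concatenation $\nu(\ba)\nu'$ to $\nu(\bc)$. Suppose that some
strand starting in $\nu(\ba)$ ends at a site to the left of its initial site. Then
$w$ begins with a permutation inside one block of $\nu(\ba)$ followed by a left
move of such a strand.
\end{lem}
\begin{proof}
Among these strands take the one, $x$, that ends furthest to the left, and let $k$
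be its initial site. It ends at $k^+$ or to the left of $k^+$. Every strand
starting between block $k^+$ and $x$ crosses $x$, for otherwise it would
contradict the choice of $x$.
\end{proof}

\begin{lem}\label{lem:cyclic}
Let $X$ be a module with top $\ba$ that is generated by $X[\ba]$, and let
$M=X\circ T$. Suppose that a submodule $N\subset M$ contains $M[\ba+\bb]$ for
every weight $\bb$ of $T$. Then $N$ contains $M[\bc]$ for every $\bc$.
\end{lem}
\begin{proof}
By (H1), $M[\bc]$ is spanned by vectors $\tau_w(y\otimes z)$, where $y\in X[\ba]$,
$0\ne z\in1_{\nu'}T$, and $w$ carries $\nu(\ba)\nu'$ to $\nu(\bc)$. We show that
they lie in $N$ by induction on the length of $w$. The induction allows us to use
any reduced expression.

If two strands of $T$ cross, then $w$ begins with a crossing of two strands of
$T$, which we absorb into $z$. So assume that none do. Then $\nu'=\nu(\bb)$, where
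$b_l$ counts the strands of $T$ ending at $l$, and $\bb$ is a weight of $T$.

If a strand of $X$ ends to the left of its initial site, use Lemma
\ref{lem:sort}. The initial factors of $\tau_w$ send $y$ into some
$X[\ba-\partial_k]$, which is zero because $\ba$ is the top.

Otherwise, a strand of $T$ ending at $l$ crosses every strand of $X$ that starts
at a site to the right of $l$. So $w$ begins with the shuffle that merges
$\nu(\ba)\nu(\bb)$ into $\nu(\ba+\bb)$, and
$\tau_w(y\otimes z)\in R\,M[\ba+\bb]\subset N$.
\end{proof}

\begin{prop}\label{prop:standard}
For every $m\in\cD$ there is a module $N$ of type $m$, generated by its top weight
space, with $\ch_m(N)=E_t(m)$.
\end{prop}
\begin{proof}
We use induction on the number of levels in $m$. For $m=1$, take the
one-dimensional module with the empty word. Otherwise write $m=m'm''$, where $m'$
collects the variables of the highest level $p$. Let $X$ be the module already
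constructed for $m''$, with top $\ba$. Let $T$ be simple of type $m'$, with top
$\bb$. By Lemma \ref{lem:mult} and Corollary \ref{cor:level}, a shift $M$ of
$X\circ T$ has $\ch_m(M)=E_t(m)$. Let $N\subset M$ be generated by the line
$M_{\ba+\bb}$.

Let $J$ be the set of $k\in\Omega$ of level at least $p$, and let $\bb+\partial v$
be a weight of $T$. By (Q2), $v\in\N^J$, while $X$ has no weight $\ba+\partial v'$
with $0\ne v'\in\N^J$. Hence
\[
\dim M_{\ba+\bb+\partial v}=\dim T_{\bb+\partial v}=\dim L(m')_{m'A^{-v}}.
\]
For $k\in J$ we have $n_k(m'')=0$, so $n_k(\ba+\bb)=n_k(m')$. By Proposition
\ref{prop:simple} (2), the simple subquotient $N^\sharp$ of $N$ already has this
dimension at the weight $\ba+\bb+\partial v$. Thus $N$ contains
$M[\ba+\bb+\partial v]$. Lemma \ref{lem:cyclic} now gives $\ch_m(N)=\ch_m(M)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:proof}
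Let $m\in\cD$, and take $N$ as in Proposition \ref{prop:standard}, with top $\ba$.
We have $D_\ba(N)=1$, and the line $N_\ba$ generates $N$. So every proper
submodule is killed by $1_{\nu(\ba)}$, and $N$ has a simple head $S$. Since
$D_\ba(S)=1$, this head is self-dual. By (H4),
\[
[N]=[S]+\sum_{S'}c_{S'}[S'],\qquad c_{S'}\in t^{-1}\N[t^{-1}].
\]
Suppose that $c_{S'}\ne0$ and that $S'$ has a weight. Its top is $\ba+\partial v$
with $0\ne v\ge0$, so it has type $m'=mA^{-v}<m$. The monomials of $\ch_{m'}(S')$
occur in $E_t(m)$, so $\ch_{m'}(S')\in\cU$ by Lemma \ref{lem:U} (2) and $(\ast)$.
Its only maximal monomial is $m'$, by Proposition \ref{prop:simple} (1). Hence
$m'$ is dominant by Lemma \ref{lem:U} (3), and $\ch_{m'}(S')=B_t(m')$ by Lemma
\ref{lem:indep}. Taking characters, we obtain
\[
E_t(m)\in B_t(m)+\sum_{m'<m,\ m'\text{ dominant}}t^{-1}\N[t^{-1}]\,B_t(m').
\]
Inverting this unitriangular system shows that $B_t(m)$ lies in the set
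\eqref{eq:def}. As $B_t(m)$ is bar-invariant, it equals $\chi_{q,t}(L(m))$. The
theorem is now \eqref{eq:spec}. \qed

\section{Proof of Proposition \ref{prop:simple}}\label{sec:simple}

We construct operators on $\bigoplus_\ba M_\ba$ that satisfy \eqref{eq:rel}, and
then apply the usual highest weight argument. Elements of $R$ of high degree act
by zero on any given module. So we may complete $R$ with respect to its grading,
and from now on $P$ and $P_\ba$ denote rings of power series.

\subsection{Difference operators}
Regard an element of $P_\ba$ as a function $F(X)$ of a family $X=(X_l)_{l\in W}$
of sets of variables, with $|X_l|=a_l$. Write $l(y)$ for the site of the variable
$y$, and $X^{x\to l}$ for the family in which $x$ has been transferred to $l$.

Factor $\lambda_{ij}=\alpha_{ij}\beta_{ij}$ by putting
\[
(\alpha_{ij},\beta_{ij})=(\lambda_{ij},1)\ \text{ if }i<j,\qquad
(1,\lambda_{ij})\ \text{ if }i>j,\qquad
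\bigl(\br{u+d_i}^{-1},\br{u-d_i}^{-1}\bigr)\ \text{ if }i=j.
\]
This induces a factorization $\lambda_{kl}=\alpha_{kl}\beta_{kl}$ for
$l\in\Sigma$. For auxiliary $l$, put $\alpha_{kl}=\lambda_{kl}$ and
$\beta_{kl}=1$. For $k\in\Omega$ and $g\in\C[[x]]$, define
\begin{align*}
(e_k(g)F)(X)&=\sum_{x\in X_{k^+}}g(x)\prod_{y\ne x}\alpha_{k,l(y)}(x-y)\cdot
F(X^{x\to k}),\\
(f_k(g)F)(X)&=\sum_{x\in X_k}g(x)\prod_{y\ne x}\beta_{k,l(y)}(x-y)\cdot
F(X^{x\to k^+}),\\
(\phi_k(u)F)(X)&=\prod_y\lambda_{k,l(y)}(u-y)\cdot F(X).
\end{align*}
Here $y$ runs over all the variables of $X$, and the last product is expanded in
$\C((u))[[X]]$. The operator $e_k(g)$ changes $\ba$ into $\ba-\partial_k$, and
$f_k(g)$ changes it into $\ba+\partial_k$.

\begin{lem}\label{lem:rel}
After rescaling each $e_k$ by a nonzero constant, these operators satisfy
\eqref{eq:rel} for all $k,l\in\Omega$.
\end{lem}
\begin{proof}
The second relation is \eqref{eq:tel}. For the first, let $k=(i,p)$ and $l=(j,s)$.
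Consider the terms of $e_k(g)f_l(g')$ and $f_l(g')e_k(g)$ in which $e_k$ transfers
$x$ and $f_l$ transfers $y\ne x$. They can differ only in the factors involving
both $x$ and $y$. With $u=x-y+p+d_i-s-d_j$, these factors are
\[
\alpha_{ij}(u+d_j)\beta_{ji}(-u+d_i)\qquad\text{and}\qquad
\alpha_{ij}(u-d_j)\beta_{ji}(-u-d_i).
\]
For $i>j$ both are $1$. For $i<j$ their ratio is
$\theta_{ij}(u)\theta_{ji}(-u)=1$. For $i=j$ both are
$-\br u^{-1}\br{u+2d_i}^{-1}$. So these terms cancel in the commutator.

The same variable can be transferred twice only if $k=l$. The commutator is then
multiplication by
\[
\Bigl(\sum_{x\in X_{k^+}}-\sum_{x\in X_k}\Bigr)\,g(x)g'(x)
\prod_{y\ne x}\lambda_{k,l(y)}(x-y).
\]
The only $\lambda_{kl}$ with a pole at $0$ are $\lambda_{kk^+}$ and
$\lambda_{kk}$. Their poles are simple, with opposite residues. So this expression
is a nonzero constant times the sum of the residues of $g(u)g'(u)\phi_k(u)$ at the
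points $u=x\in X_{k^+}\cup X_k$. That sum is the coefficient of $u^{-1}$ in our
expansion.
\end{proof}

\subsection{Action on modules}
Let $\sigma_k\in R$ be the product of $\tau$'s that performs the left move from
$\ba$ to $\bb=\ba-\partial_k$. Let $\cE_k$ be the set of maps $P_\ba\to P_\bb$
induced by $\Delta_\bb P\sigma_k$. The operator $\Delta_\bb$ divides by the
Vandermonde determinants of the blocks and then symmetrizes. So $\cE_k$ consists
of the maps
\[
F\longmapsto\sum_{x\in X_{k^+}}G(x;X)\,
\frac{\prod_{l\in W_k,\ l\to k}\ \prod_{y\in X_l}(x-y)}
{\prod_{y\in X_{k^+}\setminus\{x\}}(x-y)}\,F(X^{x\to k}).
\]
Here $l\to k$ means an arrow between the colours, and $G$ is any power series that
is symmetric in each block once $x$ is removed. By Lemma \ref{lem:pole} and our
choice of arrows, $\prod_{y\ne x}\alpha_{k,l(y)}(x-y)$ is the displayed fraction
times an invertible series of this kind. Moreover, every such $G$ is a polynomial
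in $x$ over $P_\bb$, and also over $P_\ba$. Therefore
\begin{equation}\label{eq:E}
\cE_k=\sum_gP_\bb\,e_k(g)=\sum_ge_k(g)\,P_\ba .
\end{equation}
The same holds for the right move and the $f_k(g)$.

Thus our operators come from elements of $R$. If $r\in R1_{\nu(\ba)}$ kills
$P_\ba=\Delta_\ba P$, then $r\Delta_\ba=0$, so $r$ kills $M_\ba$ for every module
$M$. Hence the operators act on $\bigoplus_\ba M_\ba$, and \eqref{eq:rel} and
\eqref{eq:E} hold there.

\begin{lem}\label{lem:gen}
Let $V_\ba\subset M_\ba$ be $P_\ba$-submodules whose direct sum is stable under all
$e_k(g)$ and $f_k(g)$. Then the (possibly ungraded) $R$-submodule $N\subset M$ that
they generate has $N_\ba=V_\ba$ for all $\ba$.
\end{lem}
\begin{proof}
Put $V[\ba]=PV_\ba$. This space is stable under $H_\ba$, and
$\Delta_\ba V[\ba]=V_\ba$. Let $\bb=\ba-\partial_k$. We have
$\sigma_kP=P\sigma_k$ and $1\in P\Delta_\bb P$. So \eqref{eq:E} gives
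$\sigma_kV[\ba]\subset P\cE_kV_\ba\subset V[\bb]$. The same holds for right moves.

By (H1), it remains to show that $\tau_wV[\ba]\subset V[\bc]$ whenever $w$ carries
$\nu(\ba)$ to $\nu(\bc)$. We use induction on the length of $w$ and, for fixed
length, on the total distance between the initial and final sites of the strands.
If this distance is zero, then $\bc=\ba$ and $\tau_w\in H_\ba$. Otherwise, by Lemma
\ref{lem:sort} or its mirror image, we may assume that $\tau_w$ begins with an
element of $H_\ba$ followed by a move that decreases the distance. The induction
hypothesis applies to the rest of $\tau_w$.
\end{proof}

\subsection{End of the proof}
(1) Suppose that the joint kernel of all the $e_k(g)$ in $S_\bb$ is nonzero. This
is the case for $\bb=\ba$. By \eqref{eq:E} the kernel is stable under $P_\bb$, so it
contains a vector $y\ne0$ killed by the maximal ideal of $P_\bb$. Consider the span
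of all products of $f$'s applied to $y$. It is stable under the rings $P_\bc$ by
\eqref{eq:E} for the $f$'s, and then under the $e$'s by \eqref{eq:rel}. Since $S$
is simple, Lemma \ref{lem:gen} shows that this span is all of
$\bigoplus_\bc S_\bc$. Hence $S_\bb=\C y$, and every weight is $\bb+\partial v$
with $v\ge0$. In particular $\bb=\ba$. This proves (1), and shows that the joint
kernel of the $e$'s is $S_\ba$.

(2) The series $\phi_k(u)$ acts on $y$ by the scalar
$\prod_l\lambda_{kl}(u)^{a_l}$, whose pole has order $n_k(\ba)$ by Lemma
\ref{lem:pole}. For $k\in J$, the series $\psi_k(m;u)$ is therefore this scalar
times a unit $\rho_k\in\C[[u]]$. Replace $\phi_k$ by $\rho_k\phi_k$ and $e_k(g)$ by
$e_k(\rho_kg)$. The relations \eqref{eq:rel} are preserved, and now
$\phi_k(u)y=\psi_k(m;u)y$ for all $k\in J$.

Fix $v\in\N^J$. Let $\mathbf e$ and $\mathbf f$ run over the formal products of
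$e$'s and of $f$'s in which each index $k$ occurs $v_k$ times, and define scalars
by $\mathbf e\mathbf fy=c(\mathbf e,\mathbf f)y$. The vectors $\mathbf fy$ span
$S_{\ba+\partial v}$, and the maps $\mathbf e$ have no common kernel on this space.
So $\dim S_{\ba+\partial v}$ is the rank of the matrix $c$. By \S\ref{ssec:local},
$\dim L(m)_{mA^{-v}}$ is the rank of the matrix defined in the same way from a
nonzero vector of $L(m)_m$. Both matrices are computed by moving the $e$'s and the
$\phi$'s to the right with \eqref{eq:rel}. In both cases the $e$'s kill the highest
vector, and $\phi_k(u)$ acts on it by $\psi_k(m;u)$ for $k\in J$. So the two
matrices are equal. \qed

\end{document}
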